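\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Longest Relaxation Time for the $2$D Navier--Stokes Equations is Doubly Exponential in the Reynolds Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every solution of the $2D$ incompressible Navier--Stokes equations with integrable vorticity approaches a Lamb--Oseen vortex. We show that, at circulation Reynolds number $R\gg1$, the longest time this can take lies between $\exp(e^{cR})$ and $\exp(e^{CR})$ turnover times. The lower bound is attained by three viscous vortices on an expanding self-similar spiral, whose shape is made attracting by a small change in one circulation. The upper bound improves the estimate $\exp(e^{CR^2})$ of Gallay and Rodrigues.
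\end{abstract}

\section{Introduction}

The vorticity $\omega(x,t)$ of an incompressible fluid of viscosity $\nu>0$ filling the plane satisfies
\begin{equation}\label{NS}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}=\frac{i}{2\pi\bar x}.
\end{equation}
Here $\R^2$ is identified with $\mathbb C$, and $x^\perp=ix$. Every $\omega_0\in L^1(\R^2)$ generates a unique global solution, which is smooth for $t>0$; see \cite{BA,GW}. The circulation $\Gamma=\int\omega$ is conserved. Let
\[
G(y)=\frac1{4\pi}e^{-|y|^2/4},\qquad G_s(x)=\frac1s\,G\Big(\frac{x}{\sqrt s}\Big).
\]
The Lamb--Oseen vortex $\Gamma G_{\nu t}$ solves \eqref{NS}, and Gallay and Wayne \cite{GW} proved that it attracts every solution:
\begin{equation}\label{GW}
\|\omega(t)-\Gamma G_{\nu t}\|_{L^1}\to0\quad\hbox{as }t\to\infty .
\end{equation}

\medskip
This paper is about the time needed for \eqref{GW} to take effect. For $\omega_0\neq0$ with finite second moment, the Reynolds number and the turnover time are
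\[
R=\frac{\|\omega_0\|_{L^1}}{\nu},\qquad T_0=\frac{1}{\|\omega_0\|_{L^1}^2}\int_{\R^2}|x|^2|\omega_0|\,dx .
\]
Given $\delta\in(0,1)$, let $\mathcal T_\delta(R)$ be the least number $\mathcal T\geq1$ such that all solutions with Reynolds number $R$ satisfy
\[
\|\omega(t)-\Gamma G_{\nu t}\|_{L^1}\le\delta\|\omega_0\|_{L^1}\quad\hbox{for all }t\ge \mathcal T\,T_0 .
\]

\medskip
For vorticity of one sign, the entropy method of \cite{GW} gives a relaxation time that is polynomial in $R$. In general the proof of \eqref{GW} uses compactness and gives no bound. Gallay and Rodrigues \cite{GR}, who call this time the lifetime of two-dimensional turbulence, obtained for well localised data a bound of the form $\exp(e^{CR^2})$.

\medskip
The natural candidates for slow relaxation are concentrated vortices whose centres follow the point-vortex system
\begin{equation}\label{PV}
\dot z_j=\sum_{k\ne j}m_kK(z_j-z_k).
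\end{equation}
Gallay \cite{Ga} showed that such solutions are close to sums of Lamb--Oseen vortices on bounded time intervals as $\nu\to0$. Times polynomial in $R$ have been reached for dipoles, rotating pairs and polygons \cite{DG,ZZ,DD}. Recently Dolce and Tirotta \cite{DT} justified the self-similarly expanding triangles of \eqref{PV} up to a time that is a stretched exponential in $R$. They describe a scenario in which these triangles relax in a singly exponential time, and they pose the following open question: \emph{is the double exponential bound of \cite{GR} optimal, or can it be improved?}

\medskip
We show that both exponentials are needed, and that the correct inner exponent is $R$. Our starting point is the work of D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP}, who attached vortex cores of fixed size to an expanding triangle and obtained Euler flows that follow it for all time. Vortex patches near such a triangle had been treated by Zbarsky \cite{Zb}. The triangle grows like $\sqrt t$, while a viscous core grows like $\sqrt{\nu t}$. Hence diffusion alone never makes the cores overlap.

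\medskip
We use one explicit member of the classical family of expanding triangles \cite{Aref}. Let
\begin{equation}\label{star}
\zeta_*=\sqrt2-i,\qquad \rho_*=\frac{\sqrt2}{4\pi},\qquad \xi_*=\frac{\sqrt{\rho_*}}{3}\,\big(\zeta_*-3,\ \zeta_*+3,\ 4\zeta_*\big)\in\mathbb C^3 .
\end{equation}
Then $z_j(t)=t^{\frac12+i\sqrt2}\,\xi_{*j}$ solves \eqref{PV} with circulations $(2,2,-1)$. We change the third circulation slightly, and take
\begin{equation}\label{masses}
m_1=m_2=2,\qquad m_3=-1-\frac{19\pi}{8}\,\kappa\,\nu^2,
\end{equation}
where $\kappa>0$ is the absolute constant defined in \eqref{kappa}. Our first result is the following.

\begin{theorem}\label{thm1}
There are constants $c_*,C>0$ such that, for all small $\nu>0$, equation \eqref{NS} has a solution on $[1,\infty)$ with $\omega(1)\in C_c^\infty(B_1)$ and $\|\omega(1)\|_{L^1}=\sum_j|m_j|$, which satisfies
\[
\Big\|\omega(t)-\sum_{j=1}^3m_j\,G_{\nu t}\big(\cdot-z_j(t)\big)\Big\|_{L^1}\le C\nu\qquad\hbox{for }\ 1\le t\le\exp\big(e^{c_*/\nu}\big).
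\]
On the same interval the centres satisfy, for some real function $\vartheta$,
\[
\big|t^{-\frac12}z_j(t)-e^{i\vartheta(t)}\xi_{*j}\big|+\big|t\dot\vartheta(t)-\sqrt2\big|\le C\nu^{\frac14}.
\]
\end{theorem}

The second result shows that no solution can last much longer.

\begin{theorem}\label{thm2}
There is an absolute constant $C$ such that every solution of \eqref{NS} with $R\ge1$ and $T_0<\infty$ satisfies
\[
\|\omega(t)-\Gamma G_{\nu t}\|_{L^1}\le C\,\|\omega_0\|_{L^1}\Big(\frac{T_0}{t}\Big)^{\exp(-CR)}\qquad\hbox{for all }t\ge T_0 .
\]
\end{theorem}

\begin{corollary}\label{cor}
There are absolute constants $c,C>0$ such that, for every $\delta\in(0,1)$ and all $R\ge R_0(\delta)$,
\[
\exp\big(e^{cR}\big)\le\mathcal T_\delta(R)\le\exp\big(e^{CR}\big).
\]
\end{corollary}

The correction in \eqref{masses} is what allows us to reach a second exponential. Each core is deformed by the strain of the other two. As a result the shape of the triangle drifts, at a rate of order $\nu^2$ in the variable $\log t$. For $m_3=-1$ the leading term of this drift never vanishes, which is consistent with the scenario of \cite{DT}. The choice \eqref{masses} gives it a stable zero. What then limits our construction is the leakage of vorticity out of the cores, whose rate is at most $e^{-c/\nu}$.

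\medskip
The data in Theorem \ref{thm1} are prepared, and their circulations depend on $\nu$. We make no claim about triangles with the exact inviscid circulations, and we do not determine the best constants in Corollary \ref{cor}.

\medskip
The next section sets up the proofs and indicates which ideas come from earlier work.

\section{Scheme of the proof}\label{scheme}

For Theorem \ref{thm1} we follow the plan of \cite{DDMP}. We place a radial profile at each vertex of the triangle, and correct it to fourth order by solving elliptic problems in the Fourier modes $2$, $3$ and $4$. The centres are chosen to remove the first moments. The remainder is controlled by an Arnold-type quadratic form in an interior region, and by following streamlines in an exterior region.

\medskip
In \cite{DDMP} the errors decay in time, and the equations are solved backwards from a large final time. Neither is possible here, because the cores grow with the triangle and \eqref{NS} is parabolic. We solve forwards, and show that the profiles and the shape of the triangle are both damped.

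\medskip
Together with \eqref{NS} we consider the linear equation
\begin{equation}\label{lin}
\partial_tf+u\cdot\nabla f=\nu\Delta f .
\end{equation}
It preserves the sign and the integral of $f$, and no $L^p$ norm of $f$ increases. Moreover, independently of the divergence-free field $u$, we have \cite{CL}
\begin{equation}\label{nash}
\|f(t)\|_{\infty}\le\frac{C\|f(t')\|_{1}}{\nu(t-t')},\qquad t>t'.
\end{equation}
We also use the standard bounds, with $p>2$,
\begin{equation}\label{BS}
\|K*f\|_\infty\le C\|f\|_1^{\frac12}\|f\|_\infty^{\frac12},\quad \|K*f\|_\infty\le C_p\big(\|f\|_1+\|f\|_p\big),\quad \|K*f\|_4\le C\|f\|_{\frac43}.
\end{equation}
We write $\{f,g\}=\nabla^\perp f\cdot\nabla g$, $\Delta^{-1}f=\frac1{2\pi}\log|\cdot|*f$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Up to Section \ref{proof1},
\[
\ve=\sqrt\nu,\qquad L=|\log\ve|,\qquad \chi(y)=\chi_0(|y|/L),
\]
where $\ve$ is small, and $0\le\chi_0\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Constants do not depend on $\ve$ or on time. A quantity is $O(\ve^\infty)$ if it is $O(\ve^n)$ for every $n$. An example is $e^{-cL^2}$.

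\subsection{The Lamb--Oseen Vortex}

Let $(r,\theta)$ be polar coordinates for $y$, and let $s=r^2/4$. Set
\[
\cL=\Delta+\tfrac12y\cdot\nabla+1,\qquad \Psi_0=\Delta^{-1}G,\qquad A=\frac{e^s-1}{s}=\int_0^1e^{\sigma s}\,d\sigma .
\]
Then $\cL G=0$, $1\le A\le e^s$, and the derivatives of $A$ in $s$ satisfy $0<A_{ss}\le A_s\le A$. Also
\begin{equation}\label{A}
\nabla\Psi_0=\tfrac12AG\,y=-A\nabla G .
\end{equation}
Since $\{f,G\}=\frac12G\,\partial_\theta f$, the linearised Euler operator at $G$ is
\begin{equation}\label{Lambda}
\Lambda F:=\{\Psi_0,F\}+\{\Delta^{-1}F,G\}=\tfrac12G\,\partial_\theta\cB F,\qquad \cB F:=AF+\Delta^{-1}F .
\end{equation}

A function has mode $n$ if it is of the form $f_1(r)\cos n\theta+f_2(r)\sin n\theta$. Let $\mathcal S_n$ be the space of smooth functions of mode $n$ which, together with all their derivatives, grow at most polynomially. Let $\mathcal Z_n=G\,\mathcal S_n$. By Lemma \ref{invert}, for $n\ge2$ the maps $\cB:\mathcal Z_n\to\mathcal S_n$ and $\Lambda:\mathcal Z_n\to\mathcal Z_n$ are bijective, and $\cB$ is positive. In particular
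\begin{equation}\label{kappa}
\kappa:=\int_{\R^2}\Re(y^2)\,\cB^{-1}\big[\Re(y^2)\big]\,dy>0 .
\end{equation}
Here and below, $y^n$ is a complex power.

\subsection{Vortex trajectories}

As in \cite{Ga}, we write $\omega=\sum_jm_jf_j$, where each $f_j$ is a probability density solving \eqref{lin}. Let $z_j=\int xf_j\,dx$, and introduce the variables
\[
\tau=\log t,\qquad z_j(t)=\sqrt t\,\xi_j(\tau),\qquad f_j(x,t)=\frac1{\nu t}\,w_j\Big(\frac{x-z_j(t)}{\sqrt{\nu t}},\tau\Big).
\]
Thus $\int w_j=1$ and $\int yw_j=0$. With $\xi_{jk}=\xi_j-\xi_k$, the equations become
\begin{gather}
\cD_jw_j:=\partial_\tau w_j+b_j\cdot\nabla w_j-\cL w_j=0,\qquad b_j=\sum_{k=1}^3\frac{m_k}{\ve^2}(K*w_k)\Big(y+\frac{\xi_{jk}}\ve\Big)-\frac{V_j}{\ve},\label{weq}\\
\xi_j'+\frac{\xi_j}2=V_j:=\sum_{k\ne j}\frac{m_k}{\ve}\int_{\R^2}(K*w_k)\Big(y+\frac{\xi_{jk}}\ve\Big)w_j(y)\,dy.\label{Vj}
\end{gather}
The term $k=j$ is absent from \eqref{Vj} because $K$ is odd. In the same variables, system \eqref{PV} reads
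\[
\xi'=\mathcal V(\xi),\qquad \mathcal V_j(\xi)=-\frac{\xi_j}2+\sum_{k\neq j}m_kK(\xi_{jk}).
\]

We describe a triangle $\xi$ by
\[
\ell=\frac{\xi_2-\xi_1}{2},\qquad \rho=|\ell|^2,\qquad \zeta=\frac{2\xi_3-\xi_1-\xi_2}{2\ell},\qquad Z=2\xi_1+2\xi_2-\xi_3 .
\]
Near the circle $\{e^{i\vartheta}\xi_*\}$, the distance to this circle is comparable to
\[
\mathsf d(\xi)=|\zeta-\zeta_*|+|\rho-\rho_*|+|Z| .
\]
We work in the compact set $\mathscr O=\{\mathsf d\le\delta_0\}$, where $\delta_0$ is a small absolute constant fixed in Lemma \ref{ode}. There is $d>0$ such that $|\xi_{jk}|\ge d$ on $\mathscr O$ for $j\ne k$.

\subsection{Approximate solution and initial data}

For $|y|\le d/(2\ve)$, the field induced on the $j$-th core by two point vortices is
\begin{equation}\label{P}
\sum_{k\ne j}\frac{m_k}{\ve^2}\Big[K\Big(y+\frac{\xi_{jk}}\ve\Big)-K\Big(\frac{\xi_{jk}}\ve\Big)\Big]=\nabla^\perp P_j,\qquad P_j=\sum_{n\ge2}\ve^{n-2}P_{jn},
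\end{equation}
where
\[
P_{jn}=\frac{(-1)^{n-1}}{2\pi n}\sum_{k\ne j}m_k\Re\frac{y^n}{\xi_{jk}^n}.
\]
The leading term is a strain, and it is not small:
\begin{equation}\label{aj}
P_{j2}=\Re(a_jy^2),\qquad a_j=-\frac1{4\pi}\sum_{k\ne j}\frac{m_k}{\xi_{jk}^{2}} .
\end{equation}

In Section \ref{approx} we construct profiles $\Omega_j(y;\xi)$ adapted to this field. The difference $\Omega_j-G$ is a sum of terms of modes $2,3,4$, and is bounded by $C\ve^2\langle y\rangle^CG$. The solution in Theorem \ref{thm1} is defined by the data
\begin{equation}\label{data}
\xi(0)=\xi_*,\qquad w_j(y,0)=\frac{\chi(y)\,\Omega_j(y;\xi_*)}{\int\chi G}.
\end{equation}
These functions have unit mass and zero first moments, and $0\le w_j(\cdot,0)\le2G$. By the maximum principle, \eqref{nash} and \eqref{BS}, we have for all $\tau\ge0$
\begin{equation}\label{crude}
0\le w_j\le C,\qquad |b_j|\le C\ve^{-2},\qquad \int|y|^2w_j\le C\ve^{-4}.
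\end{equation}
The last bound follows from $\frac d{d\tau}\int|y|^2w_j=4-\int|y|^2w_j+2\int y\cdot b_j\,w_j$.

\subsection{The upper bound}

As in \cite{GW,GR}, Theorem \ref{thm2} is proved in two stages. Vorticity of the minority sign is first cancelled by diffusion, and relative entropy is then used. There are two points in the first stage. Vorticities of opposite signs at distance $\sqrt{\|\omega_0\|_1t}$ cancel at a rate at least $e^{-CR}$ in the variable $\log t$. Moreover, as long as little cancellation occurs, the vorticity is drawn into a disc of this radius. We obtain the first point by Moser's method \cite{M1,M2}, and the second by the symmetrisation used in vorticity confinement \cite{ISG}. They are combined in a Lyapunov function, as in the proof of Harris' theorem in \cite{HM}.

\section{Dynamics Near the Point Vortices}

Define
\[
\mathcal H(\xi)=\frac1{2\pi}\sum_{j<k}m_jm_k\log|\xi_{jk}|-\frac{\kappa\ve^4}{2}N(\xi),\qquad N(\xi)=\sum_{j=1}^3|a_j|^2 .
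\]
The gradient in $\xi_j$ is $\nabla_j=2\partial_{\bar\xi_j}$, and \eqref{aj} gives
\begin{equation}\label{gradH}
\frac{i}{m_j}\nabla_j\mathcal H=\sum_{k\ne j}m_k\Big[K(\xi_{jk})-\frac{i\kappa\ve^4}{2\pi\bar\xi_{jk}^{\,3}}\Big(\frac{a_j}{m_j}+\frac{a_k}{m_k}\Big)\Big].
\end{equation}
We will see in Lemma \ref{velocity} that the centres satisfy
\begin{equation}\label{centres}
\xi_j'+\frac{\xi_j}2=\frac i{m_j}\nabla_j\mathcal H(\xi)+O(\ve^{\frac92}),\qquad j=1,2,3 .
\end{equation}

\begin{lemma}\label{ode}
Let $\delta_0$ be small enough, and let the $m_j$ be given by \eqref{masses}. If $\xi:[0,T]\to\mathscr O$ satisfies \eqref{centres} and $\xi(0)=\xi_*$, then $\mathsf d(\xi)\le C\ve^{1/2}$ on $[0,T]$. The constant $C$ is independent of $T$.
\end{lemma}

\begin{proof}
\textbf{Step I: Reduction to one variable.} Up to an error $O(\ve^4)$, system \eqref{centres} is $\xi'=\mathcal V(\xi)$ with circulations $(2,2,-1)$. Put $p=|\zeta^2-1|^2$. For these circulations, \eqref{PV} has the classical first integrals
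\[
Z,\qquad I=4|\xi_{12}|^2-2|\xi_{13}|^2-2|\xi_{23}|^2=4\rho\,(3-|\zeta|^2),\qquad \frac{|\xi_{12}|^4}{|\xi_{13}|^2|\xi_{23}|^2}=\frac{16}p .
\]
They are homogeneous of degrees $1$, $2$ and $0$. Hence
\[
Z'=-\tfrac12Z+O(\ve^4),\qquad I'=-I+O(\ve^4),\qquad p'=O(\ve^4).
\]
At $\tau=0$ we have $Z=I=0$ and $p=8$. Thus $Z=O(\ve^4)$ and $|\zeta|^2=3+O(\ve^4)$ on $[0,T]$.

Since $p=|\zeta|^4+1-2\Re\zeta^2$ and $\Im\zeta_*^2\neq0$, the functions $|\zeta|^2$ and $p$ are coordinates near $\zeta_*$. Therefore $\zeta=\zeta(p)+O(\ve^4)$, where $\zeta(p)$ is the smooth curve through $\zeta(8)=\zeta_*$ given by
\[
\zeta(p)^2=\tfrac12(10-p)-\tfrac i2\sqrt{(16-p)(p-4)} .
\]
Subtracting the equation for $\xi_1$ from that for $\xi_2$, we find
\begin{equation}\label{ell}
\ell'=-\frac\ell2+\frac{i}{2\pi\bar\ell}\Big(1+\frac1{\bar\zeta^2-1}\Big)+O(\ve^4).
\end{equation}
It follows that
\[
\rho'=-\rho-\frac{\Im\zeta^2}{\pi p}+O(\ve^4)=-\rho+\rho_0(p)+O(\ve^4),\qquad \rho_0(p)=\frac{\sqrt{(16-p)(p-4)}}{2\pi p}.
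\]
As $p'=O(\ve^4)$ and $\rho_0(8)=\rho_*$, we conclude that $\rho=\rho_0(p)+O(\ve^4)$ on $[0,T]$.

\medskip
\textbf{Step II: The value of $N$.} For the circulations $(2,2,-1)$,
\[
a_{1}=-\frac{(1+\zeta)^2-2}{8\pi\ell^2(1+\zeta)^2},\qquad a_{2}=-\frac{(1-\zeta)^2-2}{8\pi\ell^2(1-\zeta)^2},\qquad a_3=-\frac{\zeta^2+1}{\pi\ell^2(\zeta^2-1)^2}.
\]
If $|\zeta|^2=3$ and $x=\Re\zeta$, then $p=16-4x^2$ and
\[
|1\pm\zeta|^2=4\pm2x,\qquad |(1\pm\zeta)^2-2|^2=28\pm8x-4x^2,\qquad |\zeta^2+1|^2=20-p .
\]
This gives $\sum|a_j|^2=(512+20p-p^2)/(32\pi^2\rho^2p^2)$. By Step I,
\[
N(\xi)=N_0(p)+O(\ve^4),\qquad N_0(p)=\frac18+\frac{72}{(16-p)(p-4)} .
\]
Note that $N_0(8)=19/8$ and $N_0'(8)<0$.

\medskip
\textbf{Step III: The drift.} The Hamiltonian term in \eqref{centres} does not change $\mathcal H$. The function $N$ is homogeneous of degree $-4$, and $\sum_{j<k}m_jm_k=-4\pi\kappa\ve^4N_0(8)$ by \eqref{masses}. Therefore
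\begin{align*}
\frac{d}{d\tau}\mathcal H(\xi)&=-\frac12\,\xi\cdot\nabla\mathcal H+O(\ve^{\frac92})=-\frac1{4\pi}\sum_{j<k}m_jm_k-\kappa\ve^4N(\xi)+O(\ve^{\frac92})\\
&=\kappa\ve^4\big(N_0(8)-N_0(p)\big)+O(\ve^{\frac92}).
\end{align*}
Let $h=2\pi(\mathcal H(\xi_*)-\mathcal H(\xi))$. Then $h=\log(p/8)+O(\ve^4)$, so that
\[
h'=2\pi\kappa\ve^4\big(N_0(8e^h)-N_0(8)+O(\ve^{\frac12})\big),\qquad h(0)=0 .
\]
If $\delta_0$ is small, $N_0'$ is negative and bounded away from zero on the relevant interval. Hence $hh'<0$ whenever $|h|\ge C\ve^{1/2}$. It follows that $|p-8|\le C\ve^{1/2}$, and Step I gives the lemma.
\end{proof}

\section{First Approximation on $[0,T]$}\label{approx}

In this section we fix $j$ and drop it from the notation. Thus $m=m_j$, $a=a_j$ and $P_n=P_{jn}$.

\begin{lemma}\label{profile}
For $\xi\in\mathscr O$ there are $F_2\in\mathcal Z_2$, $F_3\in\mathcal Z_3$ and $F_4\in\mathcal Z_2+\mathcal Z_4$ with the following properties. Each $F_n$ is a linear combination of finitely many fixed functions, with coefficients that are smooth in $\xi$ and in the circulations. We have
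\begin{equation}\label{quad}
\int y^2F_2\,dy=-\kappa\,\bar a/m .
\end{equation}
Set
\[
\Omega=G+\sum_{n=2}^4\ve^nF_n,\qquad \Psi=\Psi_0+\sum_{n=2}^4\ve^n\Psi_n,\qquad \Psi_n=\Delta^{-1}F_n+\frac{P_n}m .
\]
Then, along any curve $\xi:[0,T]\to\mathscr O$ with $\xi'=\mathcal V(\xi)+O(\ve^4)$,
\begin{equation}\label{residual}
\mathcal R:=(\partial_\tau-\cL)\Omega+\frac m{\ve^2}\{\Psi,\Omega\}=O\big(\ve^3\langle y\rangle^CG\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Lambda},
\[
\mathcal R=\sum_{n=2}^4\ve^{n-2}\big(m\Lambda F_n+\{P_n,G\}\big)+\sum_{n=2}^4\ve^n(\partial_\tau-\cL)F_n+m\sum_{n,l=2}^4\ve^{n+l-2}\{\Psi_n,F_l\}.
\]

\textbf{Step I: Constructing $F_2$ and $F_3$.} For $n=2,3$ take $F_n=-m^{-1}\cB^{-1}P_n$. This removes the terms of order $1$ and $\ve$, and gives
\begin{equation}\label{Psi2}
\Psi_2=-AF_2 .
\end{equation}
The operator $\cB$ commutes with rotations and reflections. Hence $\cB^{-1}P_2=f(r)\Re(ay^2)$, with $f$ independent of $a$. By \eqref{kappa} we have $\kappa=\frac12\int f|y|^4dy$, and \eqref{quad} follows.

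\medskip
\textbf{Step II: Constructing $F_4$.} By \eqref{Psi2},
\[
\{\Psi_2,F_2\}=-F_2\{A,F_2\}=-\tfrac14A_s\,\partial_\theta(F_2^2)\in\mathcal Z_4 .
\]
Thus the right hand side of
\[
m\Lambda F_4=-\{P_4,G\}-m\{\Psi_2,F_2\}+\cL F_2-D_\xi F_2\,[\mathcal V(\xi)]
\]
belongs to $\mathcal Z_2+\mathcal Z_4$, and this equation defines $F_4$. It removes the terms of order $\ve^2$, up to $\ve^2D_\xi F_2[\xi'-\mathcal V(\xi)]$. This term and all the remaining ones obey \eqref{residual}.
\end{proof}

The energy estimate needs a weight for which \eqref{A} remains true to higher order.

\begin{lemma}\label{weight}
Let $W=A+\ve^2W_2$, where $W_2=-A_sF_2/G$. Along the same curves, and for $|y|\le2L$,
\begin{gather}
|W-A|+|\nabla(W-A)|+|\partial_\tau W|\le\ve^2L^CA,\label{W1}\\
|\nabla\Psi+W\nabla\Omega|\le\ve^3L^C,\qquad |\{\Psi,W\}|\le\ve^3L^CA .\label{W2}
\end{gather}
\end{lemma}

\begin{proof}
The bound \eqref{W1} holds because $F_2\in\mathcal Z_2$ and $0<A_{ss}\le A_s\le A$. In \eqref{W2}, the terms of order $1$ vanish by \eqref{A} and radial symmetry. By \eqref{Psi2}, the coefficients of $\ve^2$ are
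\begin{gather*}
\nabla\Psi_2+A\nabla F_2+W_2\nabla G=-F_2\nabla A+\tfrac12A_sF_2\,y=0,\\
\{\Psi_0,W_2\}+\{\Psi_2,A\}=\tfrac12AG\,\partial_\theta W_2-\tfrac12A_s\,\partial_\theta\Psi_2=0 .
\end{gather*}
The other terms have the stated size, since $AG$ is bounded.
\end{proof}

\section{A Priori Estimates on $[0,T]$}\label{apriori}

\subsection{Weighted $L^2$ Spaces and Quadratic Forms}

We use the norms
\[
\|f\|_X^2=\int Af^2,\qquad \|f\|_Y^2=\|f\|_X^2+\|\nabla f\|_X^2 .
\]
The norm of $X$ controls $\|\langle y\rangle^nf\|_p$ for $1\le p\le2$ and every $n$. By the Cauchy--Schwarz inequality and \eqref{BS},
\begin{equation}\label{poisson}
|\Delta^{-1}f(y)|\le C\log(2+|y|)\,\|f\|_X,\qquad \|\nabla\Delta^{-1}f\|_4\le C\|f\|_X .
\end{equation}

For $f\in C_c^\infty(\R^2)$, symmetrisation gives $\int f\,y\cdot\nabla\Delta^{-1}f=\frac1{4\pi}(\int f)^2$. Integrating by parts, we obtain
\begin{equation}\label{Qid}
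-\int\cL f\,\cB f=\mathcal Q(f)+\frac1{8\pi}\Big(\int f\Big)^2,
\end{equation}
where
\[
\mathcal Q(f)=\int A|\nabla f|^2-\Big(1+\tfrac12A+\tfrac12\Delta A-\tfrac14y\cdot\nabla A\Big)f^2 .
\]
We need the following result of Gallay and \v Sver\'ak.

\begin{lemma}[\cite{GS1,GS2}]\label{coercive}
There are $c_0,C>0$ such that all $f\in C_c^\infty(\R^2)$ satisfy
\[
\int f\,\cB f\ge c_0\|f\|_X^2-C\mu(f)^2,\qquad \mathcal Q(f)\ge c_0\|f\|_Y^2-C\mu(f)^2,
\]
where $\mu(f)=|\int f|+|\int yf|$.
\end{lemma}

The second inequality is contained in \cite[Proposition 4.14]{GS2}. For the first, it is shown in \cite[Section 2]{GS1} that, on functions of zero mean, $\int f\,\cB f$ is coercive in $X$ modulo its kernel. This kernel is spanned by $\partial_1G$ and $\partial_2G$. The stated form follows, since the first moments control the component in the kernel and the form is bounded on $X$.

\subsection{The Velocity Field}

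We return to the solution with data \eqref{data}, and define the interior remainders
\[
\phi_j=\chi\,(w_j-\Omega_j),\qquad \Omega_j=\Omega_j(y;\xi(\tau)).
\]
For the rest of Section \ref{apriori} we assume that, on an interval $[0,T]$ and for $j=1,2,3$,
\begin{equation}\label{boot}
\xi\in\mathscr O,\qquad \|\phi_j\|_X\le\ve^{\frac52},\qquad \int(1-\chi)w_j\le\ve^{20}.
\end{equation}
By \eqref{crude} and \eqref{BS},
\begin{equation}\label{tail}
\int|y|(1-\chi)w_j\le C\ve^8,\qquad \big\|K*\big((1-\chi)w_j\big)\big\|_\infty\le C\ve^{10}.
\end{equation}
The corresponding quantities for $(1-\chi)\Omega_j$ are $O(\ve^\infty)$. Both $w_j$ and $\Omega_j$ have unit mass and zero first moments. Also $\|\phi_j\|_\infty\le C$, so that $\|\phi_j\|_{20/9}\le C\|\phi_j\|_2^{9/10}$. Consequently
\begin{equation}\label{phibounds}
\mu(\phi_j)\le C\ve^8,\qquad \|K*\phi_j\|_\infty\le C\ve^{\frac94}.
\end{equation}

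\begin{lemma}\label{velocity}
Assume \eqref{boot}. Then \eqref{centres} holds on $[0,T]$, and in particular $\xi'=\mathcal V(\xi)+O(\ve^4)$. Moreover
\begin{equation}\label{bexp}
b_j=\frac{m_j}{\ve^2}K*(\Omega_j+\phi_j)+\nabla^\perp P_j+O(\ve^3)\qquad\hbox{for }|y|\le\frac d{2\ve}.
\end{equation}
\end{lemma}

\begin{proof}
The function $\chi w_k=\chi\Omega_k+\phi_k$ is supported in $\overline{B}_{2L}$. It has mass $1+O(\ve^{20})$ and first moments $O(\ve^8)$. Its complex moments $\int y^n\chi w_k$ are $O(\ve^2)$ for $n=2,3,4$, and $\int|y|^5\chi w_k\le C$. By \eqref{quad} and \eqref{boot},
\begin{equation}\label{Sk}
S_k:=\int y^2\chi w_k=-\ve^2\kappa\,\frac{\bar a_k}{m_k}+O(\ve^{\frac52}).
\end{equation}
Expand $K(x-y)=\frac i{2\pi}\sum_{n\geq0}\bar y^n\bar x^{-n-1}$, and use \eqref{tail}. This gives
\begin{equation}\label{far}
(K*w_k)(x)=K(x)+\frac{i\bar S_k}{2\pi\bar x^3}+O(\ve^6)\qquad\hbox{for }|x|\ge\frac d{2\ve}.
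\end{equation}

In \eqref{Vj} we may replace $w_j$ by $\chi w_j$, with an error $O(\ve^{19})$. We insert \eqref{far} and expand in $y$ in the same way, to find
\[
V_j=\sum_{k\ne j}m_k\Big[K(\xi_{jk})+\frac{i\ve^2(\bar S_j+\bar S_k)}{2\pi\bar\xi_{jk}^{\,3}}\Big]+O(\ve^5).
\]
By \eqref{Sk} and \eqref{gradH}, this is \eqref{centres}. In particular $V_j=\sum_{k\ne j}m_kK(\xi_{jk})+O(\ve^4)$, while the right hand side of \eqref{far} is $K(x)+O(\ve^5)$. Substituting in \eqref{weq}, and using \eqref{P} and \eqref{tail}, we obtain \eqref{bexp}.
\end{proof}

\subsection{Exterior Estimate}

The strain $P_{j2}$ may be stronger than the confining drift in $\cL$. We therefore use a barrier that is constant on the streamlines of the strained vortex.

\begin{lemma}\label{exterior}
There are $c_*,C>0$, independent of $\ve$ and $T$, such that \eqref{boot} implies
\[
w_j\le Ce^{-|y|^2/6}+g_j,\qquad 0\le g_j\le C,\qquad \int g_j\,dy\le\tau\,e^{-2c_*/\nu}\qquad\hbox{on }[0,T].
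\]
\end{lemma}

\begin{proof}
We drop the index $j$. Let $\alpha\le d/4$ be a small constant and $r_0$ a large one. For $|y|\le2\alpha/\ve$ define
\[
q=\exp\big(4\pi\Psi_0+4\pi\ve^2P/m\big).
\]
By \eqref{bexp} and \eqref{phibounds}, in this region
\begin{equation}\label{bq}
b=\frac{m}{4\pi\ve^2}\nabla^\perp\log q+O(1).
\end{equation}
The function $\Psi_0-\frac1{2\pi}\log|y|$ has Gaussian decay, as do its derivatives. We also have
\[
|P|+|\partial_\tau P|+|y||\nabla P|+|y|^2|\nabla^2P|\le C|y|^2 .
\]
Put $\beta=\alpha^2+r_0^{-1}$. On the annulus $r_0\le|y|\le2\alpha/\ve$ it follows that
\[
\big|q-|y|^2\big|+|\partial_\tau q|+|y|\,|\nabla q-2y|\le C\beta|y|^2,\qquad |\Delta q|\le C,\qquad |b\cdot\nabla q|\le C|y| .
\]
The last bound comes from \eqref{bq}, and $C$ does not depend on $\alpha$ or $r_0$. On this annulus,
\begin{align*}
e^{q/5}\,\cD e^{-q/5}&=\frac{y\cdot\nabla q}{10}-\frac{|\nabla q|^2}{25}-\frac15\big(\partial_\tau q+b\cdot\nabla q-\Delta q\big)-1\\
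&=\Big(\frac1{25}+O(\beta)\Big)|y|^2 .
\end{align*}
We fix $\alpha$ and $r_0$ so that, on the annulus, this expression is positive and $\frac56|y|^2\le q\le\frac54|y|^2$.

Let $\Theta=C_0\,\chi_0(\ve|y|/\alpha)\,e^{-q/5}$. By \eqref{crude} and \eqref{data}, we can choose the constant $C_0$ so that $\Theta>w$ on $B_{r_0}\times[0,T]$, and $\Theta\ge w$ at $\tau=0$. Put $g=(w-\Theta)_+$. Since
\[
\cD f=\partial_\tau f+\dv\big((b-\tfrac12y)f-\nabla f\big),
\]
Kato's inequality gives
\[
\frac d{d\tau}\int g\le-\int_{\{w>\Theta\}}\cD\Theta\le\int_{\alpha/\ve\le|y|\le2\alpha/\ve}|\cD\Theta|\le C\ve^{-4}e^{-\alpha^2/(6\nu)} .
\]
The lemma follows with $c_*=\alpha^2/14$.
\end{proof}

\subsection{Interior Estimate}

The next estimate uses Arnold's form with a weight adapted to the approximate solution, as in \cite{DDMP,GS2,DG}.

\begin{lemma}\label{interior}
If \eqref{boot} holds and $T\le e^{c_*/\nu}$, then $\|\phi_j\|_X\le\ve^3L^C$ on $[0,T]$.
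\end{lemma}

\begin{proof}
We drop the index $j$, and write $\tilde w=w-\Omega$ and $\varphi=\Delta^{-1}\phi$. By \eqref{bexp},
\[
b=\frac m{\ve^2}\nabla^\perp(\Psi+\varphi)+\tilde b,\qquad |\tilde b|\le\ve^3L^C\quad\hbox{on }B_{2L}.
\]
Multiplying the equation $\cD\tilde w=-\cD\Omega$ by $\chi$, we get $\partial_\tau\phi=\cL\phi+I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=-\frac m{\ve^2}\big(\{\Psi,\phi\}+\chi\{\varphi,\Omega\}\big),&
I_2&=-\Big(\frac m{\ve^2}\nabla^\perp\varphi+\tilde b\Big)\cdot\nabla\phi,\\
I_3&=-\chi\big(\mathcal R+\tilde b\cdot\nabla\Omega\big),&
I_4&=\big((b-\tfrac12y)\cdot\nabla\chi+\Delta\chi\big)\tilde w-2\dv(\tilde w\nabla\chi).
\end{align*}
Set $h=W\phi+\varphi$ and $\mathcal E=\int h\phi$. By Lemma \ref{coercive}, \eqref{W1}, \eqref{poisson} and \eqref{phibounds},
\begin{gather}
\tfrac12c_0\|\phi\|_X^2-C\ve^{16}\le\mathcal E\le C\|\phi\|_X^2,\label{equiv}\\
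\|A^{-\frac12}h\|_2\le C\|\phi\|_X,\qquad \|A^{-\frac12}\nabla h\|_2\le CL\|\phi\|_Y .\label{dual}
\end{gather}
We have $\frac12\mathcal E'=\int h\,\partial_\tau\phi+\frac12\int\phi^2\partial_\tau W$, and we estimate the terms in turn.

\medskip
First, $h=\cB\phi+(W-A)\phi$. By \eqref{Qid}, Lemma \ref{coercive} and \eqref{W1},
\begin{align*}
\int h\,\cL\phi+\frac12\int\phi^2\partial_\tau W&\le-\mathcal Q(\phi)-\int\big(\nabla\phi+\tfrac12y\phi\big)\cdot\nabla\big((W-A)\phi\big)+\ve^2L^C\|\phi\|_X^2\\
&\le-\big(c_0-\ve^2L^C\big)\|\phi\|_Y^2+C\ve^{16}.
\end{align*}

For $I_1$, integration by parts gives
\begin{align*}
-\frac{\ve^2}m\int hI_1={}&-\frac12\int\{\Psi,W\}\phi^2+\int\phi\,\nabla^\perp\varphi\cdot(\nabla\Psi+W\nabla\Omega)\\
&-\int(1-\chi)W\phi\,\{\varphi,\Omega\}-\int\Omega\,\varphi\,\{\varphi,\chi\}.
\end{align*}
The first two integrals are bounded by $\ve^3L^C\|\phi\|_X^2$, by \eqref{W2} and \eqref{poisson}. The last two are taken over the annulus $\mathcal A=\{L\le|y|\le2L\}$. There $|W\nabla\Omega|\le L^C$ and $\Omega=O(\ve^\infty)$, while $\|\phi\|_{L^{4/3}(\mathcal A)}=O(\ve^\infty)\|\phi\|_X$. Hence
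\[
\Big|\int hI_1\Big|\le\ve L^C\|\phi\|_X^2 .
\]

By \eqref{dual}, \eqref{phibounds} and \eqref{residual},
\[
\Big|\int hI_2\Big|\le C\ve^{\frac14}\|\phi\|_Y^2,\qquad \Big|\int hI_3\Big|\le\ve^3L^C\|\phi\|_X .
\]

Finally, Lemma \ref{exterior} and the bound on $T$ give
\[
\int_{\mathcal A}A\tilde w^2\le C\int_{|y|\ge L}e^{-|y|^2/12}\,dy+Ce^{L^2}e^{-c_*/\nu}=O(\ve^\infty).
\]
By \eqref{crude} and \eqref{dual}, this implies $|\int hI_4|=O(\ve^\infty)\|\phi\|_Y$.

\medskip
We add these estimates, and use Young's inequality and \eqref{equiv}. For small $\ve$,
\[
\mathcal E'\le-c_0\|\phi\|_Y^2+\ve^6L^C\le-c\,\mathcal E+\ve^6L^C .
\]
By \eqref{data}, $\mathcal E(0)=O(\ve^\infty)$. Hence $\mathcal E\le\ve^6L^C$ on $[0,T]$, and \eqref{equiv} gives the result.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{proof1}

The data \eqref{data} consist of three smooth bumps of one sign each, supported in disjoint discs of radius $2\ve L$ around the points $\xi_{*j}\in B_1$. Thus $\omega(1)$ has the required properties.

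At $\tau=0$ the conditions \eqref{boot} hold strictly. Let $T\le e^{c_*/\nu}$ be maximal such that they hold on $[0,T]$. By Lemmas \ref{velocity}, \ref{ode}, \ref{interior} and \ref{exterior}, on this interval
\[
\mathsf d(\xi)\le C\ve^{\frac12},\qquad \|\phi_j\|_X\le\ve^3L^C,\qquad \int(1-\chi)w_j=O(\ve^\infty).
\]
For small $\ve$ these bounds are strictly stronger than \eqref{boot}. By continuity, $T=e^{c_*/\nu}$.

It follows that $\|w_j-G\|_1\le C\ve^2$ for $\tau\le e^{c_*/\nu}$, which is the first estimate of the theorem. Define $\vartheta$ by $e^{i\vartheta}=\ell/|\ell|$. The bound on $\mathsf d(\xi)$ gives $|\xi-e^{i\vartheta}\xi_*|\le C\ve^{1/2}$. Since $\bar\zeta_*^2-1$ is purely imaginary, \eqref{ell} gives
\[
\frac{d\vartheta}{d\tau}=\Im\frac{\ell'}\ell=\frac1{2\pi\rho_*}+O(\ve^{\frac12})=\sqrt2+O(\nu^{\frac14}).
\]
This completes the proof. \qed

\section{Proof of Theorem \ref{thm2}}

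By the scaling and reflection symmetries of \eqref{NS}, we may assume that
\[
\|\omega_0\|_1=\int|x|^2|\omega_0|=1,\qquad \Gamma\ge0,\qquad \nu=1/R\le1 .
\]
By \eqref{nash} and \eqref{BS}, $\|\omega(t)\|_\infty\le C/(\nu t)$ and $\|u(t)\|_\infty\le C/\sqrt{\nu t}$. A nonnegative subsolution $f$ of \eqref{lin} with mass at most $1$ therefore satisfies
\begin{equation}\label{mom}
\frac d{dt}\int|x|^2f\le4\nu+\frac{C}{\sqrt{\nu t}}\Big(\int|x|^2f\Big)^{\frac12}.
\end{equation}
Taking $f=|\omega|$, we get $\int|x|^2|\omega(t)|\le Ct/\nu$ for $t\ge1$.

\subsection{Decay of the Negative Vorticity}

Let $\omega^\pm$ be the positive and negative parts of $\omega$. For integers $n\ge0$ set
\[
\mu_n^\pm=\int\omega^\pm(4^n),\qquad M_n^\pm=2^{-n}\int|x|\,\omega^\pm(4^n),\qquad \Delta_n=\mu_n^--\mu_{n+2}^- .
\]
The functions $\int\omega^\pm(t)$ are nonincreasing, and their difference is $\Gamma\geq0$.

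\begin{lemma}\label{step}
There are absolute constants $C_1,C_2\ge1$ such that, with $E=e^{C_2/\nu}$, the numbers $J_n=\sum_\pm(M_n^\pm-C_1\mu_n^\pm)_+$ satisfy
\[
J_{n+1}\le\tfrac12J_n+E\Delta_n,\qquad \mu_n^-\le J_n+E\Delta_n .
\]
\end{lemma}

\begin{proof}
We use only the bounds $\|\omega(t)\|_1\le1$ and $\|\omega(t)\|_\infty\le C/(\nu t)$. They are invariant under parabolic scaling, so we may take $n=0$. Let $f_\pm$ solve \eqref{lin} with $f_\pm(1)=\omega^\pm(1)$. Then $\omega=f_+-f_-$ and $\omega^\pm\le f_\pm\le C/\nu$. Moreover
\begin{equation}\label{overlap}
\int\min(f_+,f_-)(t)=\mu_0^--\int\omega^-(t)\le\Delta_0\qquad\hbox{for }1\le t\le16 .
\end{equation}
Let $B$ be a disc of radius $\varrho\ge1$, and apply Lemma \ref{harnack} to $f_+$ and $f_-$. The two subsets of $B\times(6,7)$ that it provides intersect in a set of measure at least $|B|/2\geq1$. Hence
\begin{equation}\label{cancel}
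\min_\pm\int_1^4\!\!\int_Bf_\pm\le e^{C_\varrho/\nu}\int_6^7\!\!\int_B\min(f_+,f_-).
\end{equation}

Any two points at distance less than $1$ lie in a common disc $B_2(k)$ with $k\in\mathbb Z^2$, and these discs have bounded overlap. In each disc, either of the functions $f_\pm$ may be bounded by $C/\nu$. By \eqref{cancel} and \eqref{overlap},
\begin{equation}\label{close}
\int_1^4\!\!\iint_{|x-x'|<1}\frac{f_+(x,t)f_-(x',t)}{|x-x'|}\le\frac C\nu\sum_{k\in\mathbb Z^2}\min_\pm\int_1^4\!\!\int_{B_2(k)}f_\pm\le e^{C/\nu}\Delta_0 .
\end{equation}

Since $K$ is odd,
\begin{align*}
\frac d{dt}\int\langle x\rangle f_\pm={}&\nu\int f_\pm\,\Delta\langle x\rangle\pm\frac12\iint\big(\nabla\langle x\rangle-\nabla\langle x'\rangle\big)\cdot K(x-x')f_\pm(x)f_\pm(x')\\
&\mp\iint\nabla\langle x\rangle\cdot K(x-x')f_\pm(x)f_\mp(x').
\end{align*}
The first two terms are bounded by $C\mu_0^\pm$, and so is the part $|x-x'|\ge1$ of the third. By \eqref{close}, there are $C_1\ge1$ and $E_1=e^{C/\nu}$ such that
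\begin{equation}\label{first}
\int|x|f_\pm(t)\le M_0^\pm+C_1\mu_0^\pm+E_1\Delta_0\qquad\hbox{for }1\le t\le4 .
\end{equation}
Take $t=4$, and use $\mu_0^\pm-\mu_1^\pm\le\Delta_0$. We get
\[
M_1^\pm-C_1\mu_1^\pm\le\tfrac12\big(M_0^\pm-C_1\mu_0^\pm\big)+(C_1+E_1)\Delta_0,
\]
which gives the first claim.

The right hand side of \eqref{first} is at most $J_0+2C_1\mu_0^\pm+E_1\Delta_0$. With $\varrho=4C_1$, Chebyshev's inequality and $\mu_0^+\ge\mu_0^-$ yield
\[
\int_{B_\varrho}f_\pm(t)\ge\tfrac12\mu_0^--\tfrac14\big(J_0+E_1\Delta_0\big)\qquad\hbox{for }1\le t\le4 .
\]
The second claim now follows from \eqref{cancel} and \eqref{overlap}.
\end{proof}

Let $U_n=\mu_n^-+\mu_{n+1}^-+J_n/(2E)$. By Lemma \ref{step},
\[
U_n-U_{n+1}\ge\frac{\Delta_n}2+\frac{J_n}{4E},\qquad U_n\le3J_n+2E\Delta_n\le12E\,(U_n-U_{n+1}).
\]
Since $J_0\le C\nu^{-1/2}$, we have $U_0\le C$. Thus $U_n\le Ce^{-n/(12E)}$, and so
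\begin{equation}\label{minority}
\int\omega^-(t)\le Ct^{-\gamma}\quad\hbox{for }t\ge1,\qquad \gamma=\frac1{17E}.
\end{equation}

\subsection{Relative Entropy}

Fix $t_1\ge1$. Let $f_\pm$ now solve \eqref{lin} with $f_\pm(t_1)=\omega^\pm(t_1)$, and let $\mu_-\le\mu_+\le1$ be their masses. We may assume $\mu_+>0$, since otherwise $\omega$ vanishes from time $t_1$ on. For $t\ge2t_1$, \eqref{nash} and \eqref{BS} give
\[
\|f_+\|_\infty\le\frac{C\mu_+}{\nu t},\qquad \|K*f_-\|_\infty\le\frac{C\mu_-}{\sqrt{\nu t}} .
\]
Following \cite{GW}, set
\[
v=\log\frac{f_+}{\mu_+G_{\nu t}},\qquad S=\int f_+v,\qquad D=\int f_+|\nabla v|^2 .
\]
By \eqref{mom}, $\int|x|^2f_+(2t_1)\le Ct_1/\nu$. Hence $S(2t_1)\le C\nu^{-2}$.

We have $S'=-\nu D+\int f_+\,u\cdot\nabla v$. The field $K*f_+$ does not contribute to the last integral, because it is divergence-free and $\int f_+\,x\cdot(K*f_+)=0$. The Gaussian logarithmic Sobolev inequality states that $S\le\nu tD$. Therefore
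\[
S'\le-\frac\nu2D+\frac{1}{2\nu}\|K*f_-\|_\infty^2\le-\frac S{2t}+\frac{C\mu_-^2}{\nu^2t},
\]
and $S(t)\le C\nu^{-2}\big((t_1/t)^{1/2}+\mu_-^2\big)$ for $t\ge2t_1$. By the Csisz\'ar--Kullback inequality,
\[
\|\omega(t)-\Gamma G_{\nu t}\|_1\le\sqrt{2\mu_+S}+2\mu_-\le\frac C\nu\Big((t_1/t)^{\frac14}+\mu_-\Big).
\]

For $t\ge4$ choose $t_1=\sqrt t$. By \eqref{minority}, the right hand side is at most $C\nu^{-1}t^{-\gamma/2}$. The left hand side is also at most $2$, for all $t$. Interpolating with weights $\nu$ and $1-\nu$, and noting that $(C/\nu)^\nu$ is bounded, we get
\[
\|\omega(t)-\Gamma G_{\nu t}\|_1\le Ct^{-\nu\gamma/2}\qquad\hbox{for }t\ge1 .
\]
Since $\nu\gamma/2\ge e^{-CR}$, Theorem \ref{thm2} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Theorem \ref{thm2} gives $\log\mathcal T_\delta(R)\le e^{CR}\log(C/\delta)$.

For the lower bound, take as initial datum the function $\omega(1)$ of Theorem \ref{thm1}. It has $T_0\le1$, and its Reynolds number $R=\nu^{-1}\sum|m_j|\sim5/\nu$ takes all large values. The points $0,\xi_{*1},\xi_{*2},\xi_{*3}$ are distinct. Hence, uniformly for $0<t\le\exp(e^{c_*/\nu})-1$,
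\[
\|\omega(1+t)-\Gamma G_{\nu t}\|_1=\sum_j|m_j|+\Gamma+o(1)=8+o(1)\quad\hbox{as }\nu\to0 .
\]
This exceeds $\|\omega(1)\|_1=5+o(1)$. Thus $\mathcal T_\delta(R)\ge\exp(e^{c_*/\nu})-1$.
\end{proof}

\appendix

\section{Linearisation Around the Lamb--Oseen Vortex}

The invertibility of $\Lambda$ on modes $n\ge2$ is known; see \cite{Ga}. We include a short proof, which also gives the sign of $\kappa$.

\begin{lemma}\label{invert}
Let $n\ge2$. The maps $\cB:\mathcal Z_n\to\mathcal S_n$ and $\Lambda:\mathcal Z_n\to\mathcal Z_n$ are bijective, and $\int F\,\cB F\ge\frac15\|F\|_X^2$ for all $F\in\mathcal Z_n$.
\end{lemma}

\begin{proof}
Since $e^s-1\ge s+\frac12s^2+\frac16s^3\ge\frac54s^2$, we have $A^{-1}\le\frac45n^2r^{-2}$. Every $\varphi$ of mode $n$ with $\nabla\varphi\in L^2$ therefore satisfies
\begin{equation}\label{hardy}
\int A^{-1}\varphi^2\le\frac45\int|\nabla\varphi|^2 .
\end{equation}
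If $F\in\mathcal Z_n$ and $\varphi=\Delta^{-1}F$, then $\|\nabla\varphi\|_2^2=-\int F\varphi$. By \eqref{hardy} and the Cauchy--Schwarz inequality, $-\int F\varphi\le\frac45\|F\|_X^2$. This proves the inequality, and the injectivity of $\cB$.

Let $h\in\mathcal S_n$. By \eqref{hardy} and the Lax--Milgram theorem, there is $\varphi$ of mode $n$ with $\nabla\varphi\in L^2$ and $\Delta\varphi+A^{-1}\varphi=A^{-1}h$. Its radial coefficients $f$ satisfy $|f|^2\le2\int|ff'|\,dr\le C\|\nabla\varphi\|_2^2$. Thus $\varphi$ is bounded, and by interior elliptic estimates so are all its derivatives. The functions $(AG)^{\pm1}$ and their derivatives grow at most polynomially, so $F=A^{-1}(h-\varphi)$ belongs to $\mathcal Z_n$. The function $\varphi-\Delta^{-1}F$ is bounded, harmonic and of mode $n$, hence zero. Therefore $\cB F=h$.

The claim for $\Lambda$ follows from \eqref{Lambda}, since $\partial_\theta^2=-n^2$ on $\mathcal S_n$.
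\end{proof}

\section{A Weak Harnack Inequality}

We write the drift in divergence form, as in \cite{Os}, and adapt the argument of Moser \cite{M2}, which uses an idea of Bombieri and Giusti \cite{BG}. We give the details because the stream function is not uniformly bounded, and because the dependence on $\nu$ is essential.

\begin{lemma}\label{harnack}
Let $0<\nu\le1$, and let $u=K*\omega$ be smooth and bounded on $\R^2\times[1,7]$, with $\|\omega(t)\|_1\le1$. Let $f\ge0$ be a bounded solution of \eqref{lin} for $1<t\le7$, and let $B$ be a disc of radius $\varrho\ge1$. Then
\[
f\ge e^{-C_\varrho/\nu}\int_1^4\!\!\int_Bf
\]
on a subset of $B\times(6,7)$ of measure at least $\frac34|B|$. The constant $C_\varrho$ depends only on $\varrho$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\varrho$. We may assume $B=B_\varrho(0)$. By adding a constant to $f$ and letting it tend to zero, we may also assume $\inf f>0$. The function
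\[
\psi(x,t)=\frac1{2\pi}\int\log\frac{|x-x'|}{1+|x'|}\,\omega(x',t)\,dx'
\]
satisfies $u=\nabla^\perp\psi$. By Minkowski's inequality, $\|\psi(t)\|_{L^6(B_{3\varrho})}\le C$. Equation \eqref{lin} reads
\begin{equation}\label{divform}
\partial_tf=\dv\big(\nu\nabla f+\psi\nabla^\perp f\big).
\end{equation}
Put $g=\nu\log f$ and $F=e^g=f^\nu$. For $0\le r\le1$, let $D_r=B_{(1+r)\varrho}\times(1,4+r)$.

\medskip
\textbf{Step I: The logarithm.} Let $\eta\in C_c^\infty(B_{3\varrho})$ be radial, nonincreasing and equal to $1$ on $B_{2\varrho}$. Let $\bar g(t)=\int\eta^2g/\int\eta^2$. Multiplying $f$ by a constant, we arrange that $\bar g(6)=0$. By \eqref{divform},
\[
\frac d{dt}\int\eta^2g=\int\eta^2|\nabla g|^2-2\int\eta\nabla\eta\cdot\big(\nu\nabla g+\psi\nabla^\perp g\big)\ge\frac12\int\eta^2|\nabla g|^2-C .
\]
We use the weighted Poincar\'e inequality $\int\eta^2(g-\bar g)^2\le C\int\eta^2|\nabla g|^2$ of \cite{M1}. It shows that, for some $C_3$, the function $k(t)=\bar g(t)+C_3(t-6)$ satisfies
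\[
k'\ge c\int_{B_{2\varrho}}(g-\bar g)^2,\qquad k(6)=0 .
\]
Let $\sigma\ge10C_3$. If $t<6$ and $g>\sigma$, then $g-\bar g\ge\sigma/2+|k|$. If $t>6$ and $g<-\sigma$, then $\bar g-g\ge\sigma/2+|k|$. In either case, the set of such $x\in B_{2\varrho}$ has measure at most $Ck'/(\sigma/2+|k|)^2$. Integrating in time, we get
\begin{equation}\label{weakL1}
\big|\{g>\sigma\}\cap D_1\big|+\big|\{g<-\sigma\}\cap(B\times(6,7))\big|\le C/\sigma .
\end{equation}
By the second of these bounds, $f\ge e^{-C/\nu}$ on three quarters of $B\times(6,7)$. It remains to prove that $\iint_{D_0}f\le e^{C/\nu}$.

\medskip
\textbf{Step II: Reverse H\"older inequalities.} Let $0\le r'<r\le1$ and $\delta=r-r'$. Let $\eta(x,t)$ now be a cutoff that equals $1$ on $D_{r'}$ and vanishes near the top and the lateral boundary of $D_r$, with $|\nabla\eta|+|\partial_t\eta|\le C/\delta$. For $0<p\le\frac12$ put $h=f^{p/2}$ and $\beta=1+p/\nu$. By \eqref{divform},
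\begin{align*}
\frac d{dt}\int\eta^2h^2&=\frac{4\nu(1-p)}p\int\eta^2|\nabla h|^2-4\int\eta h\nabla\eta\cdot\big(\nu\nabla h+\psi\nabla^\perp h\big)+\int h^2\partial_t(\eta^2)\\
&\ge\frac\nu p\int\eta^2|\nabla h|^2-\frac{C\beta}{\delta^2}\int_{B_{(1+r)\varrho}}(1+\psi^2)h^2 .
\end{align*}
We integrate from any time up to the top of $D_r$, and use the $L^6$ bound on $\psi$. This gives
\[
\sup_t\int\eta^2h^2+\frac1\beta\iint\eta^2|\nabla h|^2\le\frac{C\beta}{\delta^2}\|h\|_{L^3(D_r)}^2 .
\]
By Ladyzhenskaya's inequality, $\|h\|_{L^4(D_{r'})}\le C\beta\delta^{-1}\|h\|_{L^3(D_r)}$. With $q=3p/(2\nu)$, this reads
\[
\|F\|_{L^{4q/3}(D_{r'})}\le\Big(\frac{C(1+q)}\delta\Big)^{3/q}\|F\|_{L^q(D_r)},\qquad 0<q\le\frac3{4\nu}.
\]

Given $q\in(0,1]$, choose $n\ge0$ such that $q_0=\nu^{-1}(3/4)^n$ lies in $(3q/4,q]$. Apply the last inequality with the exponents $q_i=(4/3)^iq_0$ and the gaps $2^{-i-1}\delta$, for $0\le i<n$. The product of the constants is at most $(C/\delta)^{12/q_0}$, with $C$ independent of $n$. Using H\"older's inequality to pass from $q_0$ to $q$, we obtain
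\begin{equation}\label{RH}
\|F\|_{L^{1/\nu}(D_{r'})}\le(C/\delta)^{16/q}\,\|F\|_{L^q(D_r)},\qquad 0<q\le1 .
\end{equation}

\medskip
\textbf{Step III: Conclusion.} Let
\[
\lambda(r)=\log\|F\|_{L^{1/\nu}(D_r)}=\nu\log\iint_{D_r}f .
\]
This function is finite and nondecreasing. Suppose that $\lambda=\lambda(r)\ge(C_4/\delta)^{64}$, where $C_4$ is a large constant. Take $q=\lambda^{-1}\log\lambda\le\frac12$. We split $D_r$ according to whether $g\le\lambda/2$ or not. By H\"older's inequality and \eqref{weakL1},
\[
\iint_{D_r}F^q\le Ce^{q\lambda/2}+e^{q\lambda}(C/\lambda)^{1-q\nu}\le C\lambda^{\frac12}.
\]
Hence \eqref{RH} gives, if $C_4$ is large enough,
\[
\lambda(r')\le\frac{\lambda}{\log\lambda}\Big(16\log\frac C\delta+\frac12\log\lambda\Big)\le\frac34\lambda .
\]
In all cases, therefore, $\lambda(r')_+\le\frac34\lambda(r)_++C(r-r')^{-64}$. Iterating this along $r_i=i/(i+1)$, we find $\lambda(0)\le C$. This is the required bound.
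\end{proof}

\end{document}
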